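\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\G{\mathbb{G}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mean}{\operatorname*{mean}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\renewcommand\hat{\widehat}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}

\begin{document}

\title{Bounded translational multi-tiles are lattice multi-tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose $f\in L^1(\R^d)$ has compact support and tiles by translations along a nonempty multi-set of bounded density. We prove that $f$ also tiles along a lattice, with a possibly different weight. Hence every bounded measurable set that multi-tiles $\R^d$ by translations is a lattice multi-tile, and has a Riesz basis of exponentials. For convex polytopes this solves a problem of Gravin, Robins and Shiryaev in all dimensions.

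Our second result is that the translation set of such a tiling, with $f\neq0$, is a finite sum of measures each of which has a nonzero period.

Finally, for every $d\geq2$ we construct a Schwartz function that tiles $\R^d$ along a uniformly discrete set but along no lattice.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Multiple tilings and lattices}
Let $f\in L^1(\R^d)$, let $\Lambda\subset\R^d$ be a discrete multi-set, and write $\delta_\Lambda=\sum_{\lambda\in\Lambda}\delta_\lambda$. We say that $f+\Lambda$ tiles with weight $w$ if
$$f*\delta_\Lambda(x)=\sum_{\lambda\in\Lambda}f(x-\lambda)=w\quad\text{a.e.}$$
When $f=\chi_\Omega$ is an indicator function and $w\geq1$, we say that $\Omega$ multi-tiles with multiplicity $w$. The multi-set $\Lambda$ has bounded density if the number of its points in a unit ball, counted with multiplicity, is uniformly bounded. For a tiling by a nonzero $f\geq 0$ this is automatic, as one sees by integrating over balls. Lattices always have full rank.

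By a theorem of Venkov (\cite{Ven54}) and McMullen (\cite{McM80}), a convex body that tiles with multiplicity one also does so along a lattice. For higher multiplicities only the lattice case is well understood: the polytopes that multi-tile along a given lattice were characterized by Bolle (\cite{Bol94}) for convex polygons, and by Lev and Liu (\cite{LL19}) in general. Gravin, Robins and Shiryaev asked whether there are any other multi-tiles (\cite{GRS12}, Problem 7.3).

\begin{problem}\label{GRS}
If a convex polytope multi-tiles $\R^d$ by translations, must it multi-tile along a lattice, with a possibly different multiplicity?
\end{problem}

Progress so far has come from showing that $\Lambda$ is a finite union of translated lattices. Kolountzakis (\cite{Kol00}) proved this for convex polygons other than parallelograms. Gravin, Kolountzakis, Robins and Shiryaev (\cite{GKRS13}) proved it for convex polytopes in $\R^3$ other than two-flat zonotopes, for which it can fail. The passage to a single lattice is due to Liu (\cite{Liu18}).

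\begin{thm}[Liu]\label{Liu}
If $f\in L^1(\R^d)$ tiles along a finite union of translated lattices, then it tiles along a lattice.
\end{thm}

This settles Problem \ref{GRS} in the plane, where it was independently solved by Yang (\cite{Yan18}), and in $\R^3$ apart from two-flat zonotopes. To our knowledge the problem has remained open in every dimension $d\geq3$. Liu also asked whether Theorem \ref{Liu} holds without the assumption on the translation set, a question raised on the real line by Kolountzakis and Lev (\cite{KL16}).

\subsection{Main results}
\subsubsection{From arbitrary tilings to lattice tilings}
For compactly supported functions, no structure of $\Lambda$ needs to be assumed.

\begin{thm}\label{main}
Suppose $f\in L^1(\R^d)$ has compact support, $\Lambda$ is a nonempty multi-set of bounded density, and $f+\Lambda$ tiles with some weight. Then there is a lattice $L\subset\R^d$ such that $f+L$ tiles, with a possibly different weight.
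\end{thm}

\begin{corollary}\label{sets}
A bounded measurable set that multi-tiles $\R^d$ by translations also multi-tiles along a lattice. In particular, Problem \ref{GRS} has an affirmative answer in every dimension.
\end{corollary}

It is essential that the multiplicity may change. Greenfeld and Tao (\cite{GT24}) found bounded tiles in high dimensions with no periodic tiling of multiplicity one, and an example in $\R^3$ is announced in \cite{Ope26}. Corollary \ref{sets} shows that the periodic tiling conjecture becomes true once higher multiplicities are allowed. Our proof gives no bound on the multiplicity.

\subsubsection{Structure of the translation set}
Leptin and M\"uller (\cite{LM91}) and Kolountzakis and Lagarias (\cite{KL96}) showed that a nonzero compactly supported function on $\R$ tiles along a set of bounded density only if the set is a finite union of arithmetic progressions. We prove the following counterpart in $\R^d$.

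\begin{thm}\label{structure}
Let $f\neq0$ and $\Lambda$ be as in Theorem \ref{main}. Then there are nonzero vectors $v_1,\dots,v_N\in\R^d$ such that
$$(\delta_0-\delta_{v_1})*\cdots*(\delta_0-\delta_{v_N})*\delta_\Lambda=0.$$
Moreover $\delta_\Lambda=\mu_1+\cdots+\mu_N$, where $\mu_i$ is a $v_i$-periodic measure with bounded real masses on a set of bounded density.
\end{thm}

In $\Z^d$, decompositions of this kind are due to Kari and Szabados (\cite{KS20}), Bhattacharya (\cite{Bha20}), and Greenfeld and Tao (\cite{GT21}). Herva and Kari (\cite{HK25}) study subsets of $\R^d$ annihilated by a finitely supported measure. The main point of Theorem \ref{structure} is that such an annihilator exists, however irregular $f$ may be. Finer results for tilings by axis-parallel polygonal sets are in \cite{DGGM26}.

\subsubsection{Functions of unbounded support}
Without compact support, Liu's question has a negative answer for $d\geq2$.

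\begin{thm}\label{counter}
For every $d\geq2$ there are a Schwartz function $f$ and a uniformly discrete set $\Lambda\subset\R^d$ such that $f+\Lambda$ tiles with weight $1$, but $f$ does not tile along any lattice with any weight.
\end{thm}

We do not know whether such an example exists for $d=1$. Bounded density cannot be omitted from Theorem \ref{main} either; see Section \ref{unbounded}.

\subsection{An application to Riesz bases}
A bounded measurable lattice multi-tile $\Omega$ has a Riesz basis of exponentials in $L^2(\Omega)$. This was proved by Grepstad and Lev (\cite{GL14}) when the boundary has measure zero, and by Kolountzakis (\cite{Kol15}) in general. Corollary \ref{sets} removes the lattice from the hypothesis.

\begin{corollary}
If a bounded measurable set $\Omega\subset\R^d$ tiles or multi-tiles by translations, then $L^2(\Omega)$ has a Riesz basis of exponentials.
\end{corollary}

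{\bf Organization.} Section \ref{prelim} collects the tools. Theorem \ref{structure} is proved in Section \ref{pf-structure}, in a stronger form which is needed later. Theorem \ref{main} is proved in Section \ref{pf-main}. Section \ref{examples} contains the examples, including the proof of Theorem \ref{counter}.

{\bf Notation.} We write $e(t)=e^{2\pi it}$, $\T=\R/\Z$ and $\Delta_v=\delta_0-\delta_v$. The uniform probability measure on the segment $[0,v]$ is $\beta_v$, so that $\partial_v\beta_v=\Delta_v$, where $\partial_v=v\cdot\nabla$. An empty convolution is $\delta_0$.

A function $m$ on a Euclidean space is \emph{sparse} if it is bounded and $\{m\neq0\}$ has bounded density. We identify it with the measure $\sum m(x)\delta_x$. A \emph{configuration} is a sparse complex function with finitely many values, for instance $\delta_\Lambda$. A \emph{rational structure} on a real vector space is the $\Q$-span of a basis.

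\section{Preliminaries}\label{prelim}
\subsection{Fourier analysis}
Put $\hat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. Expanding $f*\delta_L$ in a Fourier series, one sees that $f$ tiles along a lattice $L$ if and only if $\hat f$ vanishes on $L^*\setminus\{0\}$, where $L^*$ is the dual lattice.

There is $\varphi\in C_c^\infty(\R^d)$ with $\hat\varphi>0$: multiply the autocorrelation of a nonzero test function by a Gaussian. Given $f,\Lambda$ as in Theorem \ref{main}, let $g$ be the Laplacian of $f*\varphi$. Then
\begin{equation}\label{g}
g\in C_c(\R^d),\qquad g*\delta_\Lambda=0,\qquad \{\hat g=0\}=\{\hat f=0\}\cup\{0\}.
\end{equation}

\subsection{Solutions of linear equations}
Let $\F$ be an algebraically closed field of characteristic $0$, let $a_1,\dots,a_N\in\F^\times$, and let $\Gamma\subset(\F^\times)^N$ be a finitely generated group. Then $\sum a_ix_i=1$ has only finitely many solutions in $\Gamma$ for which no nonempty subsum vanishes (Evertse, Schlickewei and Schmidt, \cite{ESS02}). The idea of applying this theorem to tilings comes from \cite{Liu18}.

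Let $H\subset\R^d$ be a discrete subgroup. We call a sequence $(\xi_n)$ in $\R^d$ \emph{generic for $H$} if, for every nonzero $v\in\Q H$, the number $\xi_n\cdot v$ is a nonzero integer for all large $n$.

\begin{lem}\label{ESS}
Let $\eta_n\in\Z^k$ be generic for $\Z^k$, and let $\chi_i:\Z^k\to\F^\times$ be finitely many homomorphisms with $\sum a_i\chi_i(\eta_n)=0$ for all $n$. Call $i,j$ equivalent if $\chi_i/\chi_j$ has finite order. Then the $a_i$ sum to zero over each equivalence class.
\end{lem}
\begin{proof}
Every positive integer divides $\eta_n$ for large $n$, so equivalent characters eventually agree at $\eta_n$. If the lemma fails, we may merge them and assume that the sum is nonempty, the $\chi_i$ are inequivalent and all $a_i\neq0$. Along a subsequence, a fixed set of indices gives a minimal vanishing subsum. Divide it by one of its terms. By the theorem above, some $\chi=\chi_i/\chi_j$ with $i\neq j$ takes a single value $\gamma$ at $\eta_n$ for infinitely many $n$. In the finitely generated group $\chi(\Z^k)$, the element $\gamma$ is an $M$-th power for every $M$, so $\gamma=1$. But $\ker\chi$ has infinite index and hence lies in a rational hyperplane. This contradicts genericity.
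\end{proof}

\subsection{Patterns in dense sets}
We need the multidimensional Szemer\'edi theorem.
\begin{thm}[Furstenberg and Katznelson, \cite{FK78}]\label{FK}
For all $N\geq1$ and $\delta>0$ there is $J$ such that every subset of $\{1,\dots,J\}^N$ with at least $\delta J^N$ elements contains points $z+ne_1,\dots,z+ne_N$, where $n\geq1$ is an integer and $e_1,\dots,e_N$ is the standard basis.
\end{thm}

\subsection{Periodic decompositions}
Fix $v_1,\dots,v_N\in\R^d$ and a translation-invariant mean on $\ell^\infty(\Z)$. For a bounded function $F$ on $\R^d$, let $\E_iF(x)$ be the mean of $n\mapsto F(x+nv_i)$. The operator $\E_i$ is positive, commutes with translations, and projects onto the $v_i$-periodic functions. For $S\subset\{1,\dots,N\}$, let $\E_S$ be the product of the $\E_i$, $i\in S$, in increasing order. Then $\E_SF$ has period $v_i$ for each $i\in S$.

Suppose $\Delta_{v_1}*\cdots*\Delta_{v_N}*F=0$ pointwise. Since $1-\E_i$ kills every function that $\Delta_{v_i}$ kills, we can replace the factors one at a time to get $(1-\E_1)\cdots(1-\E_N)F=0$, that is,
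\begin{equation}\label{means}
F=\sum_{S\neq\emptyset}(-1)^{|S|+1}\E_SF.
\end{equation}
This decomposition is well known, but it need not preserve sparseness. We repair it by truncation.

\begin{lem}\label{decomp}
If $m$ is sparse and $\Delta_{v_1}*\cdots*\Delta_{v_N}*m=0$, then $m=m_1+\cdots+m_N$ with $m_i$ sparse and $v_i$-periodic. The bounds on the values of $m_i$ and on the density of its support depend only on $N$ and the corresponding bounds for $m$.
\end{lem}
\begin{proof}
Let $A=\{m\neq0\}$. Consider the words $\omega$ in $1,\dots,N$ without repeated letters, the empty word included. Let $q$ be their number and put $\varepsilon=2^{-N-1}/q$. Write $[\omega]$ for the set of letters of $\omega$ and $\E_\omega$ for the corresponding product of means. Set
$$A_\omega=\{\E_\omega\chi_A\geq\varepsilon^{|\omega|}\},\qquad A(S)=\bigcup_{[\omega]\supset S}A_\omega,\qquad A^+=A(\emptyset).$$
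Means preserve a uniform bound on sums over finite subsets of unit balls. So $A^+\supset A$ has bounded density, with a bound of the required kind. The sets $A_\omega$ with $[\omega]\supset S$, and hence $A(S)$, have period $v_i$ for each $i\in S$.

Let $x\notin A(S)$. If $[\omega]\supset S$, then $\E_S\chi_{A_\omega}(x)=\chi_{A_\omega}(x)=0$. Otherwise $\E_S\E_\omega=\E_{\omega'}$, where the longer word $\omega'$ is obtained by prefixing the letters of $S\setminus[\omega]$. Since $x\notin A_{\omega'}$,
$$\E_S\chi_{A_\omega}(x)\leq\varepsilon^{-|\omega|}\E_{\omega'}\chi_A(x)\leq\varepsilon.$$
Thus $\E_S\chi_{A^+}\leq2^{-N-1}$ outside $A(S)$.

Now let $F$ be any bounded solution of the difference equation supported in $A^+$, and write
$$F=\sum_{S\neq\emptyset}(-1)^{|S|+1}\chi_{A(S)}\E_SF+F'.$$
Each term of the sum has one of the periods $v_i$ and is supported in $A^+$. So $F'$ is again a solution supported in $A^+$, and \eqref{means} gives $\sup|F'|\leq\frac12\sup|F|$. Start from $F=m$, iterate, and sum the resulting series.
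\end{proof}

\section{Proof of Theorem \ref{structure}}\label{pf-structure}
We prove a version relative to a given group of periods.

\begin{prop}\label{relative}
Let $m$ be a configuration on $\R^d$ invariant under a discrete subgroup $H$. Suppose $g\in C_c(\R^d)$, $g*m=0$, and $\hat g(\xi_n)\neq0$ along a sequence generic for $H$. Then
$$\alpha*\Delta_{v_1}*\cdots*\Delta_{v_N}*m=0$$
for some $v_1,\dots,v_N\notin\Q H$ and some nonzero finitely supported $\alpha\geq0$. If $H=\{0\}$, one can take $\alpha=\delta_0$.
\end{prop}

Every sequence is generic for $\{0\}$. So Theorem \ref{structure} follows from \eqref{g}, Proposition \ref{relative} and Lemma \ref{decomp}.

\subsection{Finitely supported annihilators}
In this subsection $\G$ is a torsion-free abelian group, viewed as a discrete group, and $p:\G\to\R^l$ is a surjective homomorphism, $l\geq0$. Put $B_r=\{x\in\G:|p(x)|\leq r\}$ and $\theta=3^{-l}/2$. A function from $\G$ to a field is \emph{free} if its translates are linearly independent. A nonzero finitely supported function is free, because the group algebra of $\G$ is a domain.

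The first lemma is a dimension count on F{\o}lner sets, in the spirit of \cite{Ele03}.

\begin{lem}\label{folner}
Given $\rho>0$ and a finite set $S\subset B_{\rho+3}$, there is a finite set $Q\subset B_3$ with the following property. Let $\F$ be a field and let $g:\G\to\F$ be free and supported in $B_1$. Let $X$ be a family of functions $m:\G\to\F$ that vanish on $B_{\rho+3}\setminus S$ and satisfy $g*m=0$ on $B_{\rho+2}$. Then
$$\dim\{\nu\in\F^Q:\ \nu*m=0\text{ on }B_\rho\text{ for all }m\in X\}>\theta|Q|.$$
\end{lem}
\begin{proof}
For $\Phi\subset\G$ let $\partial\Phi=\{x\in\Phi:x+S-S\not\subset\Phi\}$. A large box $\Phi$ in the group generated by $S$ has $|\partial\Phi|<\theta|\Phi|$. Translate $\Phi$ by $z$. The quantity
\begin{equation}\label{count}
|\Phi\cap B_1|-|\partial\Phi\cap B_3|-\theta|\Phi\cap B_3|
\end{equation}
then depends only on $p(z)$, and its integral over $\R^l$ is a positive multiple of $|\Phi|-3^l|\partial\Phi|-|\Phi|/2>0$. Fix a translate for which \eqref{count} is positive, and let $Q=\Phi\cap B_3$.

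Let $U$ be the span of $g(\cdot-t)$, $t\in B_2$. Each $h\in U$ is supported in $B_3$ and satisfies $h*m=0$ on $B_\rho$ for $m\in X$. The restriction map $U\to\F^{\Phi\cap B_1}$ is onto. Indeed, a relation $\sum_{x\in\Phi\cap B_1}a_xg(x-t)=0$ for $t\in B_2$ holds trivially for all other $t$, so all $a_x$ vanish by freeness.

Hence the functions $\nu=h\chi_\Phi$, where $h\in U$ vanishes on $\partial\Phi$, form a space of dimension at least $|\Phi\cap B_1|-|\partial\Phi\cap B_3|>\theta|Q|$. For $x\in B_\rho$ we have $\nu*m(x)=\sum_{s\in S}m(s)\nu(x-s)$. If some $\nu(x-s)\neq0$, then $x-S\subset\Phi$, and the sum equals $h*m(x)=0$.
\end{proof}

\begin{lem}\label{global}
Let $X$ be a translation-invariant family of functions on $\G$, with values in a fixed finite subset of $\C$ and with uniformly boundedly many support points in each translate of $B_1$. Suppose there is $r>0$ such that, for every finite $X_0\subset X$ and every $\rho$, some nonzero finitely supported $\nu$ on $B_r$ satisfies $\nu*m=0$ on $B_\rho$ for all $m\in X_0$. Then some nonzero finitely supported $\nu$ satisfies $\nu*m=0$ on $\G$ for all $m\in X$.
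\end{lem}
\begin{proof}
We first find an annihilator in $\ell^2(\G)$. Rescale $p$ so that $r=1$. Given $X_0$ and $\rho$, the hypothesis and Lemma \ref{folner} provide a subspace of $\C^Q$ of dimension greater than $\theta|Q|$. The orthogonal projection $\Pi$ onto it has a diagonal entry $\Pi_{xx}\geq\theta$. Translating $\Pi\delta_x/\Pi_{xx}$ by $-x$, we get a function $c$ with
\begin{equation}\label{c}
c(0)=1,\qquad \|c\|_2^2\leq1/\theta,\qquad \supp c\subset B_6,
\end{equation}
such that $c*m=0$ on $B_{\rho-3}$ for $m\in X_0$. Take a pointwise cluster point as $X_0$ and $\rho$ increase, and call it $c$ again. It satisfies \eqref{c}, and $c*m=0$ for all $m\in X$.

Let $\overline X$ be the pointwise closure of $X$. Its members obey the same bounds. The sum $c*m(x)$ has boundedly many nonzero terms, and $\{|c|>\varepsilon\}$ is finite for every $\varepsilon>0$. So $c*m(x)$ is continuous in $m\in\overline X$, and $c$ annihilates $\overline X$. Also $c$ is free, by Plancherel's theorem, since a nonzero trigonometric polynomial on the compact connected dual of $\G$ is nonzero almost everywhere. Apply Lemma \ref{folner} to $c$ and $p/6$. For each finite $Y\subset\overline X$ we get a nonzero finitely supported $\nu_Y$ on $B_{18}$ with
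\begin{equation}\label{nuY}
\nu_Y*m=0\ \text{ on }B_{18},\qquad m\in Y.
\end{equation}

Suppose no $\nu_Y$ annihilates $X$. By translation invariance there is $m_Y\in X$ with $\nu_Y*m_Y(0)\neq0$. Fix an ultrafilter on the set of all $Y$ that contains $\{Y:m\in Y\}$ for each $m\in\overline X$; ``most'' refers to this ultrafilter. For most $Y$, the function $m_Y$ has the same number $s$ of support points $x_1^Y,\dots,x_s^Y$ in $B_{18}$. Write $i\sim j$ if $x_i^Y-x_j^Y$ takes one fixed value for most $Y$. Let $I$ be a set of representatives for this equivalence relation, and put
$$m_i=\lim_Ym_Y(x_i^Y+\cdot)\in\overline X,\qquad S_i=B_{36}\cap\supp m_i,\qquad i\in I.$$
The sets $S_i$ and the set of values are finite. So for most $Y$ we have $m_Y(x_i^Y+\cdot)=m_i$ on $S_i$, and $x_j^Y-x_i^Y\in S_i$ exactly when $j\sim i$. These two facts give
$$m_Y=\sum_{i\in I}m_i(\cdot-x_i^Y)\quad\text{on }B_{18}.$$
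Most $Y$ contain all the $m_i$. Then \eqref{nuY} yields $\nu_Y*m_Y(0)=\sum_{i\in I}\nu_Y*m_i(-x_i^Y)=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{relative}}
Let $\mathfrak p$ be the kernel of the map of group algebras $\C[\R^d]\to\C[\R^d/\Q H]$. It is a prime ideal.

\smallskip
\emph{Step 1: there is $\nu\in\C[\R^d]\setminus\mathfrak p$ with $\nu*m=0$.}
Choose coordinates $(x,y)\in\R^k\times\R^l$ in which $H=\Z^k\times\{0\}$ and $g$ is supported in $\{|y|\leq1\}$. View $m$ as a function on $\T^k\times\R^l$. After dropping finitely many terms, the $\R^k$-component $\eta_n$ of $\xi_n$ lies in $\Z^k$. Put
$$g_n(y)=\int_{\R^k}g(x,y)e(-\eta_n\cdot x)\,dx,\qquad m_n(y)=\sum_{t\in\T^k}m(t,y)e(-\eta_n\cdot t).$$
Taking Fourier coefficients in $x$ gives $g_n*m_n=0$. Since $\hat g(\xi_n)\neq0$, the function $g_n\in C_c(\R^l)$ is nonzero. Its Fourier transform is nonzero on an open set, so it is free.

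To control denominators uniformly in $y$, we pass to ultrapowers, denoted by a star, along a nonprincipal ultrafilter on the positive integers. Let $Y$ be the group of finite elements of ${}^*\R^l$, and let $A$ be the quotient of ${}^*\T^k$ by its torsion subgroup $(\Q/\Z)^k$. Put $\G=A\times Y$, and let $p$ be the standard part of the $Y$-coordinate. For $z\in{}^*(\T^k\times\R^l)$, let $m^z$ be the restriction of ${}^*m(z+\cdot)$ to ${}^*\T^k\times Y$. Summing $m^z$ over cosets of the torsion subgroup gives a function $\bar m^z$ on $\G$. The family $X=\{\bar m^z\}$ is translation-invariant, and by transfer it satisfies the bounds in Lemma \ref{global}.

To check the remaining hypothesis, fix $z_1,\dots,z_s$ and $\rho$. Apply Lemma \ref{folner} in the group $Y$, taking for $S$ the points of $B_{\rho+3}$ that lie below a support point of some $m^{z_i}$. With the resulting $Q$, form the matrix over $\C[{}^*\T^k]$ with entries
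$$\sum_tm^{z_i}(t,y-q)\,\delta_t,$$
where the columns are indexed by $q\in Q$ and the rows by $(i,y)$, $y\in B_\rho$. For each standard $n$, substitute $e(-\eta_n\cdot t)\in{}^*\C$ for $\delta_t$. By transfer, Lemma \ref{folner} applies to ${}^*g_n$ over the field ${}^*\C$, so the substituted matrix has a nonzero kernel. Thus each $|Q|\times|Q|$ minor vanishes under all these substitutions. The character $\eta\mapsto e(-\eta\cdot t)$ of $\Z^k$ has finite order exactly when $t$ is torsion. By Lemma \ref{ESS}, each minor therefore has zero image in the domain $\C[A]$, and the image of the matrix has a nonzero kernel vector over $\C[A]$. This vector is a finitely supported function on $A\times Q$ that annihilates $\bar m^{z_1},\dots,\bar m^{z_s}$ on $B_\rho$.

Lemma \ref{global} now gives $\bar\nu\in\C[\G]$ annihilating $X$. After translation, $\bar\nu(0)\neq0$. Lift $\bar\nu$ to a finitely supported function $\nu_1$ on ${}^*\T^k\times Y$. Let $\alpha_M$ be the counting measure on the $M$-torsion points of $\T^k$. For each $y\in{}^*\R^l$, the function $(\nu_1*{}^*m)(\cdot,y)$ has finite support and sums to zero over each torsion coset, so some $\alpha_M$ annihilates it. Hence the internal sets
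$$\{y:(\alpha_{n!}*\nu_1*{}^*m)(\cdot,y)\not\equiv0\},\qquad n=1,2,\dots,$$
decrease and have empty intersection. By countable saturation one of them is empty. So $\alpha_M*\nu_1*{}^*m=0$ for a standard $M$.

As $m$ has locally finite support, all support points of ${}^*m$ in ${}^*\T^k\times Y$ are standard. Evaluating at standard points, we get $\alpha_M*\nu_2*m=0$, where $\nu_2$ is the restriction of $\nu_1$ to the standard points. The sum of $\alpha_M*\nu_2$ over the torsion subgroup is $M^k\bar\nu(0)\neq0$. Take for $\nu$ a finitely supported lift of $\alpha_M*\nu_2$ to $\R^d$.

\smallskip
\emph{Step 2: reduction to integers.}
Write $m=\sum_{j=1}^sa_jm^{(j)}$, where the $a_j$ are linearly independent over $\Q$ and the $m^{(j)}$ are integer-valued configurations. The vectors $(\tau a_1,\dots,\tau a_s)$, $\tau\in\operatorname{Aut}(\C)$, span $\C^s$. Indeed, their annihilator is invariant under $\operatorname{Aut}(\C)$, so it has a rational basis and must be zero. Thus the $m^{(j)}$ are linear combinations of finitely many conjugates $\tau m$. The product of the corresponding $\tau\nu$ annihilates every $m^{(j)}$ and lies outside $\mathfrak p$. Expand its coefficients in a basis over $\Q$, choose a component outside $\mathfrak p$, and clear denominators. We may therefore assume that $\nu$ has integer values and annihilates every $m^{(j)}$. After translation, $\sum_{v\in\Q H}\nu(v)\neq0$.

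\smallskip
\emph{Step 3: dilation.}
This step follows \cite{KS20}. Put $\nu^{(n)}=\sum\nu(v)\delta_{nv}$. For a prime $q$ we have $\nu^{(q)}\equiv\nu^{*q}\pmod q$, so $q$ divides all values of $\nu^{(q)}*m^{(j)}$. If $q>\|\nu\|_1\max_j\sup|m^{(j)}|$, these values must vanish. Since $\|\nu^{(q)}\|_1=\|\nu\|_1$, we can iterate. Hence $\nu^{(1+nM)}*m=0$ for all $n\geq0$, once $M$ is divisible by all the remaining primes. Choose $M$ so that also $Mv\in H$ for $v\in\Q H\cap\supp\nu$. If $\nu_0$ is the restriction of $\nu$ to $\Q H$ and $u_1,\dots,u_N$ are the other support points, then
$$\nu_0*m+\sum_i\nu(u_i)\,\delta_{u_i}*\delta_{Mu_i}^{*n}*m=0,\qquad n\geq0.$$
Convolve this with the coefficient of $z^n$ in $\prod_i(z-\delta_{Mu_i})$ and sum over $n$. The result is $\Delta_{Mu_1}*\cdots*\Delta_{Mu_N}*\nu_0*m=0$. Let $\alpha$ be the counting measure on a set of representatives of $M^{-1}H/H$. Then $\alpha*\nu_0*m$ is a nonzero scalar times $\alpha*m$, and the proposition follows. \qed

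\section{Proof of Theorem \ref{main}}\label{pf-main}
The plan is as follows. If $f$ tiles along no lattice in a rational structure $W$, then a dense part of $\Lambda$ has a partial periodicity incompatible with $W$ (Sections \ref{levels}--\ref{dense}). On the other hand, finitely many partial periodicities are always compatible with some rational structure (Section \ref{rational}). We alternate between these two facts and show that the process stops.

\subsection{Weights of box spline tilings}\label{levels}
We shall average configurations along subspaces. The next lemma ensures that the result still takes finitely many values.

\begin{lem}\label{level}
Let $v_1,\dots,v_N$ be nonzero vectors spanning $\R^r$, and let $\Theta=\beta_{v_1}*\cdots*\beta_{v_N}$. Fix a finite set $\mathcal A\subset\C$ and an integer $n$. There are only finitely many constants $w$ such that $\Theta*m=w$ for some configuration $m$ with values in $\mathcal A$ and at most $n$ support points in each unit ball.
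\end{lem}
\begin{proof}
All bounds below are independent of $m$. The letter $P$ denotes a subspace spanned by some of the $v_i$, and $C$ a coset of $P$. For a sparse function $\sigma$ on $\R^r/P$, put $[\sigma]=\sum_C\sigma(C)\operatorname{vol}_C$, where $\operatorname{vol}_C$ is Lebesgue measure on $C$. If $\sigma$ has a period $v_i\notin P$, define a sparse function on the cosets $C'$ of $P+\R v_i$ by
$$\pi_i\sigma(C')=\dist(v_i,P)^{-1}\sum_{D\subset C'}\sigma(D),$$
where $D$ runs over cosets of $P+\Z v_i$. Then $\beta_{v_i}*[\sigma]=[\pi_i\sigma]=\beta_{v_i}*[\pi_i\sigma]$, so
\begin{equation}\label{project}
\Theta*[\sigma]=\Theta*[\pi_i\sigma].
\end{equation}

Starting from $\sigma_{\{0\}}=m$, we construct uniformly sparse functions $\sigma_P$ on $\R^r/P$ with
\begin{equation}\label{stage}
\sum_{\dim P=k}\Theta*[\sigma_P]=w,\qquad k=0,\dots,r.
\end{equation}
Suppose this holds for some $k<r$, and fix $P$ of dimension $k$. Apply $\prod_{v_i\notin P}\partial_{v_i}$ to \eqref{stage}. Every term remains a measure. The term of a subspace $P'\neq P$ is $P'$-invariant, so it vanishes on each coset of $P$. The term of $P$ is carried by countably many such cosets, and so it is zero. This says that the convolution of the $\Delta_{v_i}$, $v_i\notin P$, annihilates $\sigma_P$. By Lemma \ref{decomp}, $\sigma_P=\sum_{v_i\notin P}\sigma_{P,i}$ with $\sigma_{P,i}$ uniformly sparse and $v_i$-periodic. Define $\sigma_{P'}=\sum\pi_i\sigma_{P,i}$, summing over the pairs with $P+\R v_i=P'$. Then \eqref{project} gives \eqref{stage} for $k+1$. At the end, $\sigma_{\R^r}=w$.

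For every $P$ and $C$ we have obtained the equation
\begin{equation}\label{system}
\sum_{v_i\notin P}\sigma_{P,i}(C)=\sum_{\substack{P'+\R v_j=P\\ v_j\notin P'}}\pi_j\sigma_{P',j}(C),
\end{equation}
where the right side means $m(C)$ if $P=\{0\}$, and the left side means $w$ if $P=\R^r$. Fix $\psi\in C_c(\R^r)$ with integral $1$, and put $\ell(C)=(\psi*\Theta*\operatorname{vol}_C)(0)$. This vanishes unless $C$ meets a certain fixed ball. Keep only the equations \eqref{system} for which $C$ meets this ball, and regard $w$ and the nonzero numbers $\sigma_{P,i}(D)$ in them as unknowns. There are boundedly many unknowns and nontrivial equations. The coefficients and constant terms belong to a fixed finite set. So, up to relabeling, only finitely many linear systems arise.

Each system determines $w$. To see this, multiply \eqref{system} by $\ell(C)$ and add. The unknown $\sigma_{P,i}(D)$ cancels, by \eqref{project} applied to the indicator function of $D$. What remains is $w=\sum_xm(x)\ell(\{x\})$, and this holds for every solution of the system.
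\end{proof}

\subsection{Annihilators along subspaces}\label{operators}
In this subsection we fix a subspace $V\subset\R^d$, a $\Q$-subspace $K\supset V$ such that $K/V$ is a rational structure on $\R^d/V$, a function $g\in C_c(\R^d)$, and points $\xi_n\in V^\perp$ with $\hat g(\xi_n)\neq0$. We assume that
\begin{equation}\label{generic}
\text{for each }v\in K\setminus V,\quad \xi_n\cdot v\in\Z\setminus\{0\}\ \text{ for all large }n.
\end{equation}
For a subspace $P\subset V$, a measure is \emph{of type $P$} if it has the form
\begin{equation}\label{type}
u=\alpha*\Delta_{v_1}*\cdots*\Delta_{v_N}*\Theta,\qquad v_i\in(\R^d\setminus K)\cup(V\setminus P),
\end{equation}
where $\alpha\geq0$ is nonzero and finitely supported, and $\Theta$ is a convolution of measures $\beta_v$ with $v\in P\setminus\{0\}$. This class is closed under convolution.

\begin{prop}\label{annihilate}
Let $m$ be a configuration with $g*m=0$. For each subspace $P\subset V$ there is a measure $u_P$ of type $P$ with $u_P*m=0$.
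\end{prop}
\begin{proof}
\emph{The case $P=\{0\}$.} We use downward induction on $k$ to treat all $m$ having $k$ periods in $K$ that are linearly independent modulo $V$. There are no such $m$ if $k>d$, and $k=0$ is the desired statement. Let $H$ be the group generated by these periods. By \eqref{generic}, Proposition \ref{relative} applies and gives $\alpha*\Delta_{v_1}*\cdots*\Delta_{v_N}*m=0$ with $v_i\notin\Q H$.

We replace the factors $\Delta_{v_i}$, one at a time, by measures of type $\{0\}$. For this it is enough to find an annihilator of type $\{0\}$ for any $H$-invariant configuration $m'$ that satisfies $g*m'=0$ and has a further period $v\notin\Q H$. If $v\notin K$, take $\Delta_v$. If $v\in K\setminus(\Q H+V)$, use the induction hypothesis. If $v\in\Q H+V$, then $H+\Z v$ contains a nonzero $v'\in V$, and we take $\Delta_{v'}$.

\emph{The general case.} Let $P\neq\{0\}$, and assume by induction on the dimension that $u_{P'}$ has been chosen for all $P'\subsetneq P$. Replace each factor $\Delta_v$ of $u_{P'}$ with $v\in P$ by $\beta_v$. This gives a measure $\tilde u_{P'}$ of type $P$. Let $q_{P'}(\xi)$ be the product of $\xi\cdot v$ over the replaced vectors $v\in P\setminus P'$.

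Let $\mathcal P$ be the smallest family of proper subspaces of $P$ that contains $\{0\}$ and has the following property: if $P'\in\mathcal P$ and $v$ was replaced in $u_{P'}$, then $P'+\R v\in\mathcal P\cup\{P\}$. This family is finite. Let $u$ be the convolution of the $\tilde u_{P'}$, $P'\in\mathcal P$, and put $\sigma=u*m$. Since $\partial_v\beta_v=\Delta_v$, we have $q_{P'}\hat\sigma=0$ for all $P'\in\mathcal P$.

Given $\xi\in\supp\hat\sigma$, take a maximal $P'\in\mathcal P$ orthogonal to $\xi$. As $q_{P'}(\xi)=0$, some replaced $v$ has $\xi\perp P'+\R v$, and maximality forces $P'+\R v=P$. Thus $\supp\hat\sigma\subset P^\perp$. It follows that $\sigma$ is $P$-invariant. Indeed, its convolution with a test function is killed by a power of each $\partial_v$, $v\in P$, and is therefore a bounded polynomial on each coset of $P$.

Adding factors $\beta_v$, $v\in P$, to $u$ does not change $\sigma$. So we may write $\sigma=\Theta*m'$, where $m'$ is a configuration and the vectors of $\Theta$ span $P$. The measure $\sigma$ is carried by countably many cosets $C$ of $P$, and its restriction to $C$ is
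$$\Theta*(m'\chi_C)=w(C)\operatorname{vol}_C.$$
By Lemma \ref{level}, $w$ takes finitely many values. If $w(C)\neq0$, every point of $C$ lies within a fixed distance of $C\cap\supp m'$. Hence $w$ is a configuration on $\R^d/P$. It is annihilated by the integral of $g$ along $P$, whose Fourier transform is $\hat g|_{P^\perp}$. Apply the first case in $\R^d/P$, with $V/P$ and $K/P$. The resulting annihilator of $w$ lifts to a measure $u'$ of type $P$ with $u'*\sigma=0$. Take $u_P=u'*u$.
\end{proof}

\subsection{Partial periodicity on dense subsets}\label{dense}
From now on $f$ and $\Lambda$ are as in Theorem \ref{main}, and $g$ is as in \eqref{g}.

For a subspace $Z$, a \emph{$Z$-dense sequence} is a sequence of $1$-separated sets $A_k\subset\Lambda$ such that $A_k$ lies in a ball of radius $R_k$ in a coset of $Z$, $R_k\to\infty$, and $\inf_k|A_k|/R_k^{\dim Z}>0$. Such sequences exist for $Z=\{0\}$. Fix $Z$ of the largest dimension for which one exists, and say simply \emph{dense}. (If the weight of the tiling is nonzero, then $Z=\R^d$.) A \emph{refinement} is a dense sequence obtained by passing to a subsequence and to subsets.

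A dense sequence is \emph{sparse modulo} a closed subgroup $G$ if the number of cosets $a+G$, $a\in A_k$, that meet a unit ball is bounded independently of $k$ and the ball. This passes to refinements, and it always holds for $G=\{0\}$. If it holds for $P+\Z v$, then it holds for $P+\R v$.

\begin{lem}\label{step}
Let $V,K,(\xi_n)$ be as in Section \ref{operators}, and let $(A_k)$ be a dense sequence that is sparse modulo a subspace $P\subset V\cap Z$. Then there is $v\in Z$, with $v\notin K$ or $v\in V\setminus P$, such that a refinement of $(A_k)$ is sparse modulo $P+\Z v$.
\end{lem}
\begin{proof}
By Proposition \ref{annihilate}, a measure \eqref{type} annihilates $\delta_\Lambda$. We may assume $\alpha(0)>0$. Convolve $\Theta$ with a nonnegative bump function on $P$ to get $h\in C_c(P)$ with $h\geq0$ and $h(0)>0$. Extend $h$ by zero to $\R^d$ and put
$$F(x)=\sum_s\sum_{\lambda\in\Lambda}\alpha(s)h(x-s-\lambda).$$
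This function is bounded and nonnegative, and $F\geq\alpha(0)h(0)$ on $\Lambda$. Restricting the annihilation identity to each coset of $P$ shows that $\Delta_{v_1}*\cdots*\Delta_{v_N}*F=0$ pointwise. By \eqref{means}, after refining, there are $S\neq\emptyset$ and $c>0$ with $\E_SF\geq c$ on all $A_k$. Choose $v=v_i$ with $i\in S$. Then $\E_SF\geq c$ on $A_k+\Z v$.

For a finite set $X\subset A_k+\Z v$, it follows that $\sup_t\sum_{x\in X}F(x+t)\geq c|X|$. If $X$ is $1$-separated within each coset of $P$, then each $\lambda$ contributes a bounded amount to this sum. So for such $X$, with a fixed $c'>0$,
\begin{equation}\label{many}
\text{a translate of }X-\supp h\text{ contains at least }c'|X|\text{ points of }\Lambda.
\end{equation}

Put $I_k=\{0,1,\dots,\lfloor R_k\rfloor\}$. If $v\notin Z$, apply \eqref{many} to $X=A_k+I_kv$ and pass to $1$-separated subsets. This gives a $(Z+\R v)$-dense sequence, contrary to the choice of $Z$. Hence $v\in Z$.

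The set $A_k$ meets $O(R_k^{\dim Z-\dim P})$ cosets of $P$. Discarding at most half of its points, we may assume that each coset it meets contains at least $c''R_k^{\dim P}$ of them, with $c''>0$ fixed. Suppose $J$ cosets of $P+\Z v$ meet both $A_k$ and a given unit ball. In each of them choose a coset $C_j$ of $P$ meeting $A_k$, and put $X=\bigcup_j(A_k\cap C_j)+I_kv$. Then $|X|\geq c''JR_k^{\dim P+1}$. The set $X-\supp h$ has diameter $O(R_k)$ and lies within distance $1$ of a coset of $P+\R v$. By bounded density, each of its translates contains $O(R_k^{\dim P+1})$ points of $\Lambda$. So \eqref{many} bounds $J$.
\end{proof}

A \emph{list} is a finite sequence of pairs $(P_j,v_j)$ with $v_j\in Z\setminus P_j$, where each $P_j$ is either $\{0\}$ or $\bar P_i:=P_i+\R v_i$ for some $i<j$. It is \emph{realized} if one dense sequence is sparse modulo all the groups $P_j+\Z v_j$. A rational structure $W$ on $\R^d$ \emph{fits} the list if $v_j\in W+P_j$ for all $j$. In that case, by induction, each $P_j$ is spanned by vectors of $W$.

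\begin{lem}\label{extend}
Suppose $f$ tiles along no lattice contained in the rational structure $W$. Then every realized list extends to a realized list that $W$ does not fit.
\end{lem}
\begin{proof}
Take a lattice $L\subset W$. Since $f$ does not tile along $L/n!$, there is $\xi_n\in n!L^*\setminus\{0\}$ with $\hat g(\xi_n)\neq0$. Among subspaces spanned by vectors of $L^*$, let $U$ be a minimal one that contains $\xi_n$ for infinitely many $n$, and keep only those $n$. Put $V=U^\perp$ and $K=W+V$. Then $V$ is spanned by vectors of $W$, and the minimality of $U$ gives \eqref{generic}.

Start with a sequence realizing the list and with $P=\{0\}$. Apply Lemma \ref{step}, pass to the refinement, and append $(P,v)$ to the list. If $v\in V$, replace $P$ by $P+\R v$ and repeat. Since $\dim P$ increases, we eventually get $v\notin K$, and then $v\notin W+P$.
\end{proof}

\subsection{Finding a rational structure}\label{rational}
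We first construct a finite-difference derivative that respects a given family of subspaces.

\begin{lem}\label{derivative}
Let $U_1,\dots,U_N$ be subspaces of a finite-dimensional $\Q$-vector space $E$. There is a $\Q$-linear map $x\mapsto D_x$ from $E$ to the finitely supported rational-valued functions on $E$ such that
$$\sum_yD_x(y)=0,\qquad\sum_yD_x(y)\,y=x,$$
and such that, for $x\in U_j$, the function $D_x$ sums to zero over every coset of $U_j$.
\end{lem}
\begin{proof}
Let $E=\Q^s$ and $R=\Q[\Z^s]$. Let $\mathfrak m\subset R$ be the ideal of elements of total mass zero, and let $I_j$ be the ideal generated by $\Delta_u$, $u\in U_j\cap\Z^s$. The module
$$M=\Big\{(D_1,\dots,D_s)\in R^s:\ \sum_iu_iD_i\in I_j\text{ for all $j$ and }u\in U_j\cap\Z^s\Big\}$$
is the kernel of a map of finitely generated $R$-modules. Since $\mathfrak m$-adic completion is exact on such modules, the completion of $M$ is defined by the same conditions over the completed ring. It therefore contains $(\log\delta_{e_1},\dots,\log\delta_{e_s})$, because $\sum u_i\log\delta_{e_i}=\log\delta_u$ is divisible by $\Delta_u$. Approximating this element, we find $(D_i)\in M$ with $D_i\equiv\delta_{e_i}-\delta_0\pmod{\mathfrak m^2}$. Total mass and first moment vanish on $\mathfrak m^2$, so $D_x=\sum x_iD_i$ has the required properties.
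\end{proof}

\begin{lem}\label{linear}
Let $(P_j,v_j)_{j\leq N}$ be a realized list and $E\subset Z$ a finite-dimensional $\Q$-subspace. There are $\Q$-linear maps $T:E\to Z$, arbitrarily close to the inclusion on any given finite set, such that
$$T(E\cap\bar P_j)\subset P_j+\Q v_j\quad\text{for all }j.$$
\end{lem}
\begin{proof}
Let $(A_k)$ realize the list. For each $j$, join two distinct cosets of $P_j+\Z v_j$, through $a,a'\in A_k$, if $\dist(a-a',\bar P_j)\leq1$. By sparseness this graph has bounded degree, so it has a proper coloring with boundedly many colors. Keep the color that contains the most points of $A_k$. Doing this for each $j$, we may assume that
\begin{equation}\label{rigid}
a,a'\in A_k,\quad\dist(a-a',\bar P_j)\leq1\quad\Longrightarrow\quad a-a'\in P_j+\Z v_j.
\end{equation}

Apply Lemma \ref{derivative} with $U_j=E\cap\bar P_j$. All $D_x$ are supported in one finite set $\{y_1,\dots,y_s\}$. Fix a large integer $t$. Let $A_k^+$ be the $\frac12$-neighborhood of $A_k$ in its coset of $Z$. Double the ball containing $A_k$ and choose $b$ uniformly in it. Given $J$, for all large $k$ and all $z\in\{1,\dots,J\}^s$, the point $b+t\sum z_iy_i$ lies in $A_k^+$ with probability at least $\delta$, where $\delta>0$ does not depend on $J$. Choose $J$ by Theorem \ref{FK}, and then $k$ and $b$ so that this happens for at least $\delta J^s$ values of $z$. We obtain a point $b'$, an integer $n\geq1$, and $a_1,\dots,a_s\in A_k$ with
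$$|a_i-b'-nty_i|\leq\tfrac12.$$
Define $Tx=(nt)^{-1}\sum_iD_x(y_i)a_i$. Then $Tx\in Z$ and $|Tx-x|\leq\|D_x\|_1/(2t)$. If $y_i-y_{i'}\in\bar P_j$, then \eqref{rigid} gives $a_i-a_{i'}\in P_j+\Z v_j$. For $x\in E\cap\bar P_j$, the rational weights $D_x(y_i)$ sum to zero over each coset of $\bar P_j$. Hence $Tx\in P_j+\Q v_j$.
\end{proof}

\begin{prop}\label{fit}
Every realized list is fitted by some rational structure.
\end{prop}
\begin{proof}
Put $Z_j=\bar P_1+\cdots+\bar P_j$ and $Z_0=\{0\}$, so that $P_j\subset Z_{j-1}$. Let $\mathcal E$ be the family of finite-dimensional $\Q$-subspaces of $Z_N$ that meet $\bar P_j\setminus P_j$ for every $j$. It contains the span of the $v_j$, and each member spans $Z_N$ over $\R$. Choose $E\in\mathcal E$ of minimal dimension and, subject to this, with $\sum_j\dim_\Q(E\cap Z_j)$ maximal. Pick $x_j\in E\cap\bar P_j\setminus P_j$.

Take a finite-dimensional $\Q$-space $E'$ with $E\subset E'\subset Z_N$ and $E\cap Z_j\subset\sum_{i\leq j}(E'\cap\bar P_i)$ for all $j$. Apply Lemma \ref{linear} to $E'$, with $T$ so close to the inclusion that $Tx_j\notin P_j$. Then
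$$Tx_j\in(P_j+\Q v_j)\setminus P_j,\qquad T(E\cap Z_j)\subset Z_{j-1}+\Q v_j\subset Z_j.$$
In particular $TE\in\mathcal E$. By minimality $T$ is injective on $E$, and then by maximality $TE\cap Z_j=T(E\cap Z_j)$. So $(TE\cap Z_j)/(TE\cap Z_{j-1})$ has dimension at most $1$ over $\Q$, and it is zero if $Z_j=Z_{j-1}$. Hence $\dim_\Q TE\leq\dim_\R Z_N$, and $TE$ is a rational structure on $Z_N$. Extend it to a rational structure $W$ on $\R^d$. Since $v_j\in\Q Tx_j+P_j$, it fits the list.
\end{proof}

\subsection{End of the proof}
Suppose $f$ tiles along no lattice. Start from the empty list, and apply Proposition \ref{fit} and Lemma \ref{extend} in turn. We get realized lists $\mathcal L_1\subset\mathcal L_2\subset\cdots$ and rational structures $W_i$ such that $W_i$ fits $\mathcal L_i$ but not $\mathcal L_{i+1}$. The spaces
$$\mathcal N_i=\{X\in\operatorname{End}_\R(\R^d):\ X(P+\R v)\subset P\text{ for all }(P,v)\in\mathcal L_i\}$$
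decrease, so $\mathcal N_i=\mathcal N_{i+1}$ for some $i$.

The affine space $I+\mathcal N_i$ consists of the maps $S$ such that $SP\subset P$ and $S(v+P)\subset v+P$ for all $(P,v)\in\mathcal L_i$. Write $S$ as a matrix, using a basis of $W_{i+1}$ in the source and a basis of $W_i$ in the target. Both structures fit $\mathcal L_i$, so these conditions are linear equations with rational coefficients and rational constant terms. Their rational solutions are dense in their real solutions, and the identity map is an invertible real solution. Hence there is $S\in I+\mathcal N_i$ with $SW_{i+1}=W_i$.

Now let $(P,v)\in\mathcal L_{i+1}$. Since $v\in W_{i+1}+P$ and $S\in I+\mathcal N_{i+1}$, we have
$$v\in Sv+P\subset SW_{i+1}+P=W_i+P.$$
So $W_i$ fits $\mathcal L_{i+1}$, a contradiction. This proves Theorem \ref{main}. \qed

\section{Examples}\label{examples}
\subsection{Compact support is necessary: proof of Theorem \ref{counter}}
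We first build a positive measure on a uniformly discrete subset of $\R$ whose spectrum contains no lattice. We start from a crystalline measure of the type found by Kurasov and Sarnak (\cite{KuS20}).

Fix an irrational $a>0$. Define an increasing real-analytic function $\phi$ by
$$e(\phi(x))=e(ax)\,\frac{2e(x)+1}{e(x)+2},\qquad\phi(0)=0.$$
Then $\phi'>0$ is nonconstant and $\phi(x+1)=\phi(x)+a+1$. So the inverse function $y=\phi^{-1}$ has a positive nonconstant derivative of period $a+1$. By Poisson summation,
$$\sigma_0:=\sum_{n\in\Z}y'(n)\,\delta_{y(n)}=\sum_{k\in\Z}e(k\phi).$$
The function $(2z+1)/(z+2)$ is holomorphic on the closed unit disk. Hence $\hat\sigma_0$ is a measure with mass $1$ at the origin, carried by the locally finite set
$$S_0=\{0\}\cup\{\pm(ka+j):k\geq1,\ j\geq0\}\subset\Gamma:=\Z+a\Z.$$
For a trigonometric polynomial $w$, the mass of $\hat{w\sigma_0}$ at $T$ is
$$c(w,T)=(a+1)\mean_{n\in\Z}\,y'(n)\,w(y(n))\,e(-Ty(n)).$$

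Suppose $A$ is smooth, $G$ is real-valued and analytic, $A$ and $G'$ have period $a+1$, and $G'$ is nonconstant. Then
\begin{equation}\label{vdC}
\mean_{n\in\Z}A(n)e(TG(n))\to0\qquad\text{as }|T|\to\infty.
\end{equation}
Indeed, write $G$ as a linear function plus a periodic function $G_0$. As $a$ is irrational, the mean is either zero or a single Fourier coefficient of $Ae(TG_0)$. These coefficients tend to zero uniformly by van der Corput's lemma, since $G''$ has finitely many zeros in a period. We can take $G=y$, which gives $c(w,T)\to0$ for each fixed $w$. We can also take $G=y(\cdot+r)+y$ with $r\in\Z$, or $G=y(\cdot+r)-y$ with $r\in\Z\setminus\{0\}$. The Fourier series of $y'$ shows that $G'$ is nonconstant in these cases.

Given a compact interval $I$ of positive length, take a Schwartz function $\varphi$ with $\varphi(0)=1$ and $\supp\hat\varphi\subset I$. For $T\in\Gamma$ put $h_T=\varphi*(e(T\cdot)\sigma_0)$. This is a trigonometric polynomial with frequencies in $I\cap\Gamma$, bounded uniformly in $T$. We have
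$$\frac{c(h_T,T)}{a+1}=\sum_{r\in\Z}\mean_{n\in\Z}\,y'(n)y'(n+r)\,\varphi\big(y(n)-y(n+r)\big)\,e\big(T(y(n+r)-y(n))\big).$$
By \eqref{vdC} and dominated convergence, only $r=0$ survives as $|T|\to\infty$. So $c(h_T,T)$ has a positive limit. In $c(\overline{h_T},T)$ the phase is $-T(y(n+r)+y(n))$, so this mass tends to $0$. Therefore, for a fixed $w$ and large $|T|$, the equation
\begin{equation}\label{kill}
c\big(w+zh_T+\overline{zh_T},\,T\big)=0
\end{equation}
has a solution $z\in\C$, and $z\to0$ as $|T|\to\infty$.

Fix $\kappa\notin\Q\Gamma$ and enumerate $\Gamma\setminus\{0\}$ as $\gamma_1,\gamma_2,\dots$. Put $w_0=1$ and $T_0=0$. At step $j$, choose a compact interval $I_j$ centered at $\kappa$, contained in the previous intervals and of length at most $1/j$, such that $T_{j-1}\notin S_0\pm I_j$. Apply \eqref{kill} with $I=I_j$, $w=w_{j-1}$, and a large multiple $T_j$ of $\gamma_j$. This gives a real trigonometric polynomial $w_j$ with $c(w_j,T_j)=0$ and $\sup|w_j-w_{j-1}|\leq4^{-j}$.

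Let $w=\lim w_j$, so that $\frac23\leq w\leq\frac43$. Put $\sigma=w\sigma_0$ and $S=\supp\hat\sigma$. Outside the closed set $S_0\pm I_{j+1}$, the distribution $\hat\sigma$ equals $\hat{w_j\sigma_0}$, which is a measure on a locally finite subset of $\Gamma$. Hence $\hat\sigma=\delta_0$ near $0$, $T_j\notin S$ for $j\geq1$, and $S\subset\Gamma+\{0,\pm\kappa\}$. If $\gamma\in\Gamma\pm\kappa$, then $2\gamma\notin S$. If $\gamma=\gamma_j$, then its multiple $T_j$ is not in $S$. So $S$ contains no group $\gamma\Z$ with $\gamma\neq0$.

Now we turn the masses of $\sigma$ into densities of parallel layers. Write $\sigma=\sum t_n^{d-1}\delta_{y(n)}$, where the $t_n>0$ are bounded above and away from zero. The set
$$\Lambda=\{(k/t_n,\,y(n)):k\in\Z^{d-1},\ n\in\Z\}$$
is uniformly discrete. Take $\chi\in C_c^\infty(\R^{d-1})$ supported in $\{|\xi|<\inf t_n\}$, with $\chi(0)=1$. Take $\psi\geq0$ on $\R$ with $\psi(0)=1$ and zero set exactly $S\setminus\{0\}$, given by a series of bump functions supported off $S\setminus\{0\}$ that converges in the Schwartz space. Its inverse Fourier transform $\check\psi$ satisfies $\check\psi*\sigma=1$. Define a Schwartz function $f$ by
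$$\hat f(\xi,\zeta)=\chi(\xi)\big(\psi(\zeta)+|\xi|^2e^{-\zeta^2}\big),\qquad(\xi,\zeta)\in\R^{d-1}\times\R.$$
Poisson summation gives $\sum_kf(x-k/t_n,s)=t_n^{d-1}\check\psi(s)$. Therefore $f*\delta_\Lambda=\check\psi*\sigma=1$.

Suppose $f$ tiles along a lattice $L$. By Minkowski's theorem, $L^*$ contains a nonzero point $(\xi,\gamma)$ with $\xi$ so small that $\chi(\xi)\neq0$. Since $\hat f(\xi,\gamma)=0$, we must have $\xi=0$. Then $\psi$ vanishes at all nonzero multiples of $\gamma$, so $\gamma\Z\subset S$, a contradiction. \qed

\subsection{Bounded density is necessary}\label{unbounded}
Let $\Lambda\subset\R$ contain each $n\in\Z$ with multiplicity $q_n=(2+\sqrt3)^n+(2-\sqrt3)^n$. These are positive integers with $q_{n+1}-4q_n+q_{n-1}=0$. Take $\varphi\in C_c^\infty(\R)$ with $\hat\varphi>0$, and put
$$f(x)=\varphi(x+1)-4\varphi(x)+\varphi(x-1).$$
Then $f+\Lambda$ tiles with weight $0$. But $\hat f(\xi)=(2\cos2\pi\xi-4)\hat\varphi(\xi)$ has no real zeros, so $f$ tiles along no lattice.

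\end{document}
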